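\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{assumpA}{Assumption A}
\newtheorem*{assumpB}{Assumption B}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Boundedness of monotone Hamiltonian GKM manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a torus act on a compact symplectic manifold $(M,\omega)$ of dimension $2n\geq 4$ with $c_1(M)=[\omega]$. Suppose the action is Hamiltonian and GKM. We prove that any two fixed points are joined by a chain of invariant spheres of total area at most $2n$, so that the Euler characteristic of $M$ is at most $n^{2n}$. We also prove that, for each $n$, these manifolds fall into finitely many complex cobordism classes. In particular their volumes are bounded. This answers, for GKM actions, a question of Godinho, Lindsay and Sabatini.
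\end{abstract}

\maketitle

\section{Introduction}

Let a compact torus $T$ act on a compact connected symplectic manifold $(M,\omega)$ of dimension $2n$, with moment map $\phi\colon M\to\mathfrak t^*$. The action need not be effective. We call $M$ a \emph{Hamiltonian GKM manifold} if the fixed point set $V$ is finite and the weights at each fixed point are pairwise linearly independent \cite{GKM}. Each weight $w$ at a fixed point $p$ then belongs to an invariant symplectic $2$-sphere, which joins $p$ to a second fixed point $p'$ and has weight $-w$ there. These spheres are the edges of an $n$-valent graph on $V$, the \emph{GKM graph}. We write $d_e$ for the symplectic area of the edge $e$. We call $M$ \emph{monotone} if $c_1(M)=[\omega]$.

Monotone manifolds are the symplectic counterparts of Fano manifolds. Two points of a Fano manifold are joined by a chain of rational curves, and Fano manifolds of a given dimension form finitely many deformation families \cite{C,KMM}. Godinho, Lindsay and Sabatini \cite[Question 1]{GLS} asked whether monotone manifolds having a Hamiltonian torus action with isolated fixed points form finitely many complex cobordism classes in each dimension. For toric actions this follows from the finiteness of smooth toric Fano varieties \cite{VK}. For GKM actions in dimension six it follows from \cite{CK}. The paper \cite{GLS} treats dimension eight when $b_2=1$, the index exceeds one and $b_4$ is fixed. The closest earlier work is that of Konstantis, Sabatini and Zoller \cite{KSZ}. They prove finiteness and boundedness results, including a volume bound, under the GKM$_3$ condition that any \emph{three} weights at a fixed point are independent. Holmes \cite{Ho} recently applied Gromov--Witten theory to Hamiltonian GKM manifolds, obtaining among other things cases of the symplectic Mukai inequality.

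We answer the question for all GKM actions, with no condition on the Betti numbers or the index.

\begin{assumpA}
$(M,\omega)$ is a monotone Hamiltonian GKM manifold of dimension $2n\geq 4$.
\end{assumpA}

\begin{example}\label{ex1}
A coadjoint orbit of a compact Lie group, with the action of a maximal torus and its monotone form, satisfies Assumption A if its dimension is at least four. The GKM$_3$ condition already fails for the full flag manifold of $SU(3)$, and for the Grassmannian of oriented $2$-planes in $\R^{n+2}$ with $n\geq 3$ odd.
\end{example}

\begin{example}\label{ex2}
The toric manifold $(\CP^1)^n$ satisfies Assumption A. Its graph is a cube, every edge has area $2$, and a path between opposite vertices has total area at least $2n$. For $n\geq 3$ the action stays GKM on infinitely many subtori of rank two. So the weights themselves cannot be confined to a finite list.
\end{example}

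\begin{theorem}\label{chain}
Under Assumption A, any two fixed points are joined by a path in the GKM graph whose edges have total area at most $2n$. The Euler characteristic of $M$, which is also the sum of its Betti numbers, is at most $n^{2n}$.
\end{theorem}

\begin{theorem}\label{finite}
For each $n$, the manifolds satisfying Assumption A represent only finitely many complex cobordism classes. In particular $\int_M\omega^n$ is bounded in terms of $n$.

Moreover, there is a finite list of graphs with oriented edges labelled by vectors in $\Z^r$, $r\leq n$, such that the GKM graph of every such $M$, with its weights, comes from a member of the list by a homomorphism from $\Z^r$ to the weight lattice of $T$.
\end{theorem}

The bound $2n$ is sharp by Example~\ref{ex2}. To pass from Theorem~\ref{chain} to Theorem~\ref{finite} we must control the normal bundles of the edges. Let $e$ be an edge from $p$ to $p'$ with weight $w$ at $p$. The subgroup $\ker w\subset T$ fixes the sphere, so it has the same representation at both ends. The remaining weights at $p$ and $p'$ can therefore be listed as $w_1,\dots,w_{n-1}$ and $w'_1,\dots,w'_{n-1}$ with
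\begin{equation}\label{match}
w_i'=w_i-a_iw,\qquad a_i\in\Z .
\end{equation}
We call such a listing a \emph{matching} along $e$, and the $a_i$ its \emph{degrees}. The next result does not require monotonicity.

\begin{assumpB}
$(M,\omega)$ is a Hamiltonian GKM manifold of dimension $2n$ with at most $N$ fixed points, and $1\leq d_e\leq D$ for every edge $e$.
\end{assumpB}

\begin{theorem}\label{degrees}
There is a constant $A=A(n,N,D)$ such that, under Assumption B, every edge has a matching whose degrees satisfy $|a_i|\leq A$.
\end{theorem}

The method shares some standard tools with Li's paper \cite{Li}. There the first Chern class is read off from the sums of the weights, the weights are compared along isotropy submanifolds, and localization excludes all but a short list of fixed point data. A theorem on Fano manifolds then finishes the K\"ahler case. We use the same three devices, but no integrable complex structure is available. The role of Fano theory is taken by localization on spaces of holomorphic spheres.

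We prove Theorem~\ref{degrees} by Morse theory and induction on isotropy submanifolds. We then show in Proposition~\ref{domain} that the equivariant quantum cohomology of $M$ has no zero divisors, which gives Theorem~\ref{chain}. The link between quantum products and chains of invariant curves is familiar for flag varieties from \cite{FW}. Theorem~\ref{finite} follows from the other two theorems.

The constant $A$ comes from an argument by contradiction, so our volume bound is not explicit. We do not treat actions with isolated fixed points that are not GKM, nor the part of \cite[Question 1]{GLS} on homotopy and diffeomorphism types.

\section{Some preliminary results}

Throughout this section $M$ is a Hamiltonian GKM manifold. Cohomology has rational coefficients, and a class in $H^{2j}_T$ is said to have degree $j$. We use the following notation.
\begin{itemize}
\item $S=H^*_T(\mathrm{pt})$, a polynomial ring containing the weights as linear forms, and $K$ its field of fractions;
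\item $\Gamma_p$ and $\Lambda_p$: the sum and the product of the weights at $p\in V$;
\item $[p]$: the class with value $\Lambda_p$ at $p$ and $0$ at the other fixed points;
\item $w_e$: the weight of an oriented edge $e$ at its initial point;
\item $c_e$: the value of $c_1(M)$ on the sphere $e$.
\end{itemize}
We normalize $\phi$ so that $\phi(p')-\phi(p)=d_ew_e$ when $e$ goes from $p$ to $p'$.

\begin{theorem}[\cite{AB,BV}]\label{abbv}
For $\alpha\in H^*_T(M)$ we have $\int_M\alpha=\sum_{p\in V}\alpha(p)/\Lambda_p$.
\end{theorem}

\subsection{Morse theory and the first Chern class}

Call $\xi\in\mathfrak t$ \emph{generic} if no weight vanishes on it. We refer to $\langle\phi,\xi\rangle$ as the \emph{height}. The number $\lambda_p$ of weights at $p$ that are negative on $\xi$ is the number of edges descending from $p$. The following facts are standard \cite{Ki,GKM}.
\begin{itemize}
\item The height is a perfect Morse function with index $2\lambda_p$ at $p$. It has one local minimum, so the GKM graph is connected.
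\item $H_T^*(M)$ is a free $S$-module, on which $(\alpha,\beta)=\int_M\alpha\beta$ is a perfect pairing. Restriction to $V$ gives $H_T^*(M)\otimes_SK\cong K^V$.
\item If $e$ joins $p$ to $p'$, then $w_e$ divides $\alpha(p)-\alpha(p')$ for every class $\alpha$.
\item For each $p$ there is a class $\tau_p$ of degree $\lambda_p$ which is nonzero at $p$ and vanishes at all strictly lower fixed points.
\end{itemize}

The first formula below is the form that \cite[Lemma 2.3]{Li} takes on an edge. The sum over edges is from \cite{GS,GHS}.

\begin{lemma}\label{c1}
If $e$ goes from $p$ to $p'$, then $\Gamma_p-\Gamma_{p'}=c_ew_e$, and $c_e=2+\sum_ia_i$ for every matching along $e$. Summing over unoriented edges,
$$\Big|\sum_ec_e\Big|\leq 6n^2|V|.$$
\end{lemma}

\begin{proof}
The equivariant first Chern class has value $\Gamma_p$ at $p$. Localization on the sphere gives the first formula, and \eqref{match} gives the second. By Theorem~\ref{abbv},
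$$\int_Mc_1c_{n-1}=\sum_p\Gamma_p\sum_{e\text{ at }p}\frac1{w_e}=\sum_ec_e .$$
By \cite{GS}, the left side equals $\sum_p\big(6\lambda_p(\lambda_p-1)+\tfrac12(5n-3n^2)\big)$. Each term of this sum has absolute value at most $6n^2$.
\end{proof}

\begin{lemma}\label{deep}
Fix a generic $\xi$ and a fixed point $r_0$, and put $\lambda=\lambda_{r_0}$. Call an oriented edge \emph{deep} if it ends strictly below $r_0$. Let $r_0,r_1,\dots,r_l$ be a path. Suppose that for each $j<l$ at least $\lambda$ deep edges start at $r_j$, not counting the edge to $r_{j+1}$. Then at most $\lambda$ deep edges start at $r_l$.
\end{lemma}

\begin{proof}
Let $\tau=\tau_{r_0}$. The weight of a deep edge starting at $r_j$ divides $\tau(r_j)$. Suppose $j<l$ and $\tau(r_j)\neq0$. Since $\tau$ has degree $\lambda$, the polynomial $\tau(r_j)$ is a nonzero constant times the product of the weights of $\lambda$ deep edges, none of which is the edge to $r_{j+1}$. By pairwise independence, the weight of that edge does not divide $\tau(r_j)$. So $\tau(r_{j+1})\neq0$. By induction $\tau(r_l)$ is a nonzero polynomial of degree $\lambda$, and it has at most $\lambda$ linear factors.
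\end{proof}

\subsection{Equivariant Gromov--Witten invariants}

Now suppose $M$ is monotone, so that $d_e=c_e$ is a positive integer. A \emph{decorated tree} is a finite tree with the following data.
\begin{itemize}
\item Each vertex is labelled by a fixed point.
\item Each edge is labelled by a multiplicity $m\geq1$ and an edge $e$ of the GKM graph joining the corresponding fixed points.
\item The marked points $1,\dots,s$ are distributed among the vertices.
\end{itemize}
Its \emph{degree} is the sum of the numbers $md_e$. An edge of the tree has the \emph{flag weight} $\sigma=w_e/m$ at each of its ends, where $e$ is oriented away from that end.

The next theorem is due to Liu and Sheshmani \cite{LS} for algebraic GKM manifolds and to Hirschi \cite{Hi} in the symplectic setting. We state it in genus zero, summed over all curve classes of area $d$, and with the integrals over $\overline{\mathcal M}_{0,l}$ evaluated.

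\begin{theorem}\label{gw}
For $\alpha_j\in H_T^*(M)$ there are $S$-multilinear invariants
$$\langle\alpha_1\psi^{k_1},\dots,\alpha_s\psi^{k_s}\rangle_d\in S,$$
homogeneous of degree $\sum_j(\deg\alpha_j+k_j)-(n-3+s+d)$, with $\langle\alpha,\beta,\gamma\rangle_0=\int_M\alpha\beta\gamma$ and $\langle\alpha,\beta,1\rangle_d=0$ for $d>0$.

Expand $1/(\hbar_j-\psi)$ in powers of $\psi$. The invariant with insertions $\alpha_j/(\hbar_j-\psi)$ is a sum over the isomorphism classes of decorated trees of degree $d$. A tree contributes $1/|\mathrm{Aut}|$ times the product of the following factors.
\begin{enumerate}
\item A vertex over $p$, with flag weights $\sigma_1,\dots,\sigma_l$ and set of marked points $J$, has the factor
$$\frac{\Lambda_p^{\,l-1}}{\sigma_1\cdots\sigma_l}\Big(\sum_{i=1}^l\frac1{\sigma_i}+\sum_{j\in J}\frac1{\hbar_j}\Big)^{l+|J|-3}\prod_{j\in J}\frac{\alpha_j(p)}{\hbar_j}.$$
\item An edge labelled $(e,m)$, with $w=w_e$, has the factor
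$$\frac{(-1)^mm^{2m-1}}{(m!)^2w^{2m}}\prod_{i=1}^{n-1}B(w/m,w_i,ma_i).$$
Here the matching comes from an equivariant splitting of the normal bundle of $e$, and $B(x,y,a)$ equals $\prod_{j=0}^a(y-jx)^{-1}$ for $a\geq0$ and $\prod_{j=1}^{-a-1}(y+jx)$ for $a<0$.
\end{enumerate}
\end{theorem}

For an insertion $\alpha_j$ without $\psi$, one omits $1/\hbar_j$ from the sum in (1) and replaces $\alpha_j(p)/\hbar_j$ by $\alpha_j(p)$.

The quantum product on $Q=H_T^*(M)[q]$ is defined by
$$(\alpha*\beta,\gamma)=\sum_{d\geq0}q^d\langle\alpha,\beta,\gamma\rangle_d .$$
It is $S[q]$-bilinear, and it is graded when $q$ has degree one.

\section{Proof of Theorem~\ref{degrees}}

\begin{proof}[Proof of Theorem~\ref{degrees}]
We use induction on $n$. For $n=1$ there is nothing to prove. Suppose the theorem holds in smaller dimensions and fails for $(n,N,D)$. Then there are manifolds $M_\nu$ satisfying Assumption B such that some edge of $M_\nu$ has no matching with all $|a_i|\leq\nu$.

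We pass to subsequences freely and drop $\nu$ from the notation. The words ``bounded'' and ``tends to'' refer to $\nu\to\infty$. We may assume that the graphs are all identified, and that each of the finitely many integer sequences considered below is constant or tends to $\pm\infty$.

\smallskip
{\bf Step 1. Loose weights.}
Let $e$ go from $p$ to $p'$, with weight $w$. Consider the $2n-2$ weights at $p$ and $p'$ other than those of $e$. Call two of them \emph{close} if they differ by a bounded integer multiple of $w$. This is an equivalence relation. In each class, pair off as many weights at $p$ with weights at $p'$ as possible. The weights left over are called \emph{loose} for $e$. By construction, no loose weight at $p$ is close to a loose weight at $p'$.

Each coset of $\Z w$ contains equally many weights from the two ends. So the pairing extends to a matching, which we fix. Its degrees tend to $\pm\infty$ on the loose weights and are bounded on the others. Call $e$ \emph{wild} if it has loose weights. At least one edge is wild.

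Let $\mathcal L$ be the lattice generated by all the weights of $M$. We claim:
\begin{equation}\label{basis}
\text{if $v$ is loose for $e$, then $w_e$ and $v$ form a basis of $\mathcal L$.}
\end{equation}
Let $M'$ be the component containing $e$ of the fixed set of $\ker w\cap\ker v\subset T$. It is a Hamiltonian GKM manifold. Its weights at each of its fixed points are the weights of $M$ there that lie in $\Z w+\Z v$. It satisfies Assumption B with the same $N$ and $D$.

If $\dim M'<2n$ for infinitely many $\nu$, the induction hypothesis gives a matching with bounded degrees on the coset $v+\Z w$. Then every class of close weights in this coset has equally many members at the two ends, so $v$ is not loose. Hence $M'=M$ for large $\nu$, which proves \eqref{basis}.

\smallskip
{\bf Step 2. Loose weights come in pairs.}
We claim:
\begin{equation}\label{pairs}
\begin{gathered}
\text{the loose weights for $e$ at either end split into pairs $\{v,\hat v\}$}\\
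\text{such that $v+\hat v$ is a bounded multiple of $w_e$.}
\end{gathered}
\end{equation}
Let $e$ be wild and let $u$ be loose for $e$. Write $w_i=b_iu+x_iw$ with integers $b_i\neq0$ and $x_i$. By \eqref{basis}, $b_i=\pm1$ when $w_i$ is loose. For $y\in\R$ choose $\xi$ with $w(\xi)=1$ and $u(\xi)=y$. It is generic for all but finitely many $y$, and
$$w_i(\xi)=b_iy+x_i,\qquad w_i'(\xi)=b_iy+x_i-a_i .$$
The point $p'$ is higher than $p$ by $d_e\leq D$. All areas are at least $1$, so an edge at $p'$ with $w_i'(\xi)<-D$ ends strictly below $p$. Lemma~\ref{deep}, applied to the path $p,p'$, gives
\begin{equation}\label{count}
\#\{i: w_i'(\xi)<-D\}\leq\#\{i:w_i(\xi)<0\}.
\end{equation}
Put
$$F(y)=\sum_{i\text{ loose}}\big(\one[w_i'(\xi)<0]-\one[w_i(\xi)<0]\big).$$
Then $|F|\leq n$ and $\int_\R F\,dy=\sum_{i\text{ loose}}a_i$. Let $A_0$ bound the degrees of the weights that are not loose. If $|w_i'(\xi)|>D+A_0$ for all $i$, these weights have the same sign at both ends, and \eqref{count} gives $F(y)\leq0$. The remaining $y$ form a set of measure at most $2n(D+A_0)$. So the integral of the positive part of $F$ is bounded.

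It follows that $c_e=2+\sum a_i$ is bounded above. This holds for every wild edge, and $c_e$ is bounded for the other edges. By Lemma~\ref{c1} the sum of all the $c_e$ is bounded. Hence each $c_e$ is bounded, and so is $\int|F|\,dy$.

Let $z_i$ and $z_i'$ be the values of $y$ at which $w_i(\xi)$ and $w_i'(\xi)$ vanish. Away from these values,
$$F(y)=\sum_{i\text{ loose}}b_i\big(\one[y<z_i']-\one[y<z_i]\big).$$
Group the $z_i$ and $z_i'$ of the loose weights into clusters of bounded diameter whose mutual distances tend to infinity. On a gap between clusters $F$ is a constant integer, so it vanishes there for large $\nu$. It also vanishes to the left and to the right of all the clusters.

For one cluster, let $P_\pm$ count its points $z_i$ with $b_i=\pm1$, and let $P'_\pm$ count its points $z_i'$ with $b_i=\pm1$. The total jump of $F$ across the cluster is zero, so $P_+-P_+'=P_--P_-'$. Two weights with the same $b_i$ and with zeros in the same cluster are close, so $P_+P_+'=P_-P_-'=0$. Thus all points of the cluster come from one end of $e$, and the two signs occur equally often. Pairing weights of opposite signs within each cluster proves \eqref{pairs}.

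\smallskip
{\bf Step 3. Choice of a height function.}
For each $\nu$ choose any Euclidean norm on $\mathcal L\otimes\R$. From now on, let $u$ have the largest norm among all loose weights of all edges. Say $u$ is loose for $e$ at its end $p$, and put $w=w_e$. If $f$ is any wild edge, two matched loose weights differ by $aw_f$ with $|a|\to\infty$. Therefore
\begin{equation}\label{small}
\|w_f\|/\|u\|\to0\quad\text{for every wild edge }f .
\end{equation}

By \eqref{basis}, every weight of $M$ has the form $bu+xw$ with $b,x\in\Z$. Call the weight, and its edge, \emph{short} if $b$ and $x$ are bounded, hence constant. Call it \emph{long} otherwise. We may assume that the unit vector in the direction of $(b,x)$ converges for each long weight. Fix a real number $y$ which exceeds $|x|$ for every short weight and satisfies $by+x\neq0$ for each of these limits. Choose $\xi$ with $w(\xi)=1$ and $u(\xi)=y$.

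On $\xi$, a long weight tends to $+\infty$ or to $-\infty$. A short weight has a constant nonzero value, with the sign of $b$ if $b\neq0$. In particular $\xi$ is generic for large $\nu$. Let $k(r)$ be the number of long weights at $r\in V$ that are negative on $\xi$.

Let $f$ be a short edge from $r$ to $r'$. Two weights matched along $f$ with bounded degree are both short, or both long with the same sign. So
\begin{equation}\label{tame}
k(r)=k(r')\quad\text{if $f$ is not wild.}
\end{equation}
Suppose $f$ is wild. By \eqref{small}, applied to $f$ and to $e$, the coefficient of $u$ in $w_f$ is zero. By \eqref{basis}, $w_f=\pm w$, and the loose weights for $f$ have $b=\pm1$. The two members of a pair in \eqref{pairs} are both short or both long. In either case exactly one of them is negative on $\xi$. The two ends of $f$ have equally many pairs. So if $s_f(r)$ and $s_f(r')$ count the short pairs at the two ends, then
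\begin{equation}\label{jump}
k(r)+s_f(r)=k(r')+s_f(r').
\end{equation}

The edge $e$ itself is short and wild, and $s_e(p)>0$ because $u$ is short. A short pair at the other end $p'$ would contain a weight close to $u$, which is impossible. So $s_e(p')=0$ and $k(p)<k(p')$.

\smallskip
{\bf Step 4. The contradiction.}
Let $G_1$ be the component containing $p$ of the graph formed by the short edges. The function $k$ is not constant on $G_1$. Let $k_0$ be its minimum there. Let $G_0$ be a component of the subgraph of $G_1$ spanned by the vertices with $k=k_0$. Fix a large $\nu$, and let $r_0$ be a lowest vertex of $G_0$.

No short edge descends from $r_0$. Indeed, such an edge $f$ would leave $G_0$, so it would end at a vertex with $k>k_0$. By \eqref{tame} and \eqref{jump}, $f$ would be wild with $s_f(r_0)>0$. The negative member of a short pair is the weight of a short edge descending from $r_0$. That edge has $b\neq0$, so it is not wild. By \eqref{tame} it ends at a lower vertex of $G_0$, which is absurd. Hence $\lambda_{r_0}=k_0$.

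Choose a path $r_0,\dots,r_l$ in $G_1$ with $r_0,\dots,r_{l-1}\in G_0$ and $k(r_l)>k_0$. The heights of the vertices of $G_1$ differ by bounded amounts. So, for large $\nu$, every long edge descending from a vertex of $G_1$ ends strictly below $r_0$. Lemma~\ref{deep} now gives $k(r_l)\leq k_0$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{chain}}

In this section Assumption A holds. Theorem~\ref{chain} will follow quickly from the next statement.

\begin{proposition}\label{domain}
The ring $(Q,*)$ is an integral domain.
\end{proposition}

We attach a character $\chi_p$ of $Q$ to each fixed point, and show that the two ends of an edge give characters with the same kernel. Let $\Sigma_p$ be the set of all $w_e/m$ with $e$ starting at $p$ and $m\geq1$. For $\alpha\in H_T^*(M)$ put
$$L_p(\alpha)=\alpha(p)+\sum_{d>0}q^d\Big\langle\alpha,\frac{[p]}{\hbar-\psi}\Big\rangle_d .$$

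A \emph{branch} at $p$ is the part of a decorated tree that lies beyond one flag at a vertex over $p$. Multiply the factors of its edges and of its vertices other than the root, and then multiply by $\Lambda_pq^d/(\sigma|\mathrm{Aut}|)$. Here $d$ is the degree of the branch and $\sigma\in\Sigma_p$ is its initial flag weight. Let $T_\sigma$ be the sum of these contributions over the unmarked branches with initial weight $\sigma$. Let $T_\sigma(\alpha)$ be the sum over those with one marked point, carrying $\alpha$. For $\sigma=w_e/m$, both series lie in $q^{md_e}K[[q]]$.

The next lemma is Givental's description of canonical coordinates by localization \cite{Gi}. We include the computation.

\begin{lemma}\label{char}
There are series $u_p\in qK[[q]]$ such that $L_p(\alpha)=e^{u_p/\hbar}R_p(\alpha;\hbar)$, where
\begin{equation}\label{Rp}
R_p(\alpha;\hbar)=\alpha(p)+\sum_{\sigma\in\Sigma_p}T_\sigma(\alpha)\,e^{u_p/\sigma}\frac{\sigma}{\hbar+\sigma}.
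\end{equation}
The maps $\chi_p(\alpha)=R_p(\alpha;0)/R_p(1;0)$ define an isomorphism of $K[[q]]$-algebras from $Q\otimes_{S[q]}K[[q]]$ onto $K[[q]]^V$.
\end{lemma}

\begin{proof}
Put $f_p(z)=\sum_\sigma T_\sigma e^{z/\sigma}$, and let $u_p\in qK[[q]]$ be the solution of $u_p=f_p(u_p)$. Consider a vertex over $p$ with $s$ distinguished inputs, which are marked points or marked branches. Let $y$ be the sum of their terms in the bracket of Theorem~\ref{gw}(1). Summing that power of the bracket over all sets of unmarked branches at the vertex gives
$$Z_s(y)=\sum_{k\geq0}\frac1{k!}\sum_{\sigma_1,\dots,\sigma_k}T_{\sigma_1}\cdots T_{\sigma_k}\Big(y+\sum_j\frac1{\sigma_j}\Big)^{k+s-3}.$$
When $k+s\geq3$, the inner sum is the derivative of order $k+s-3$ of $e^{yz}f_p(z)^k$ at $z=0$. The two forms of the Lagrange inversion formula therefore give
$$Z_2(y)=\frac{e^{yu_p}}{y},\qquad Z_3(y)=\frac{e^{yu_p}}{1-f_p'(u_p)}.$$

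In a tree contributing to $L_p(\alpha)$, the second marked point sits at a vertex over $p$. The trees with the first marked point at the same vertex, together with the constant term, give $\alpha(p)\hbar^{-1}Z_2(1/\hbar)$. The trees with the first marked point on a branch of initial weight $\sigma$ give $T_\sigma(\alpha)\hbar^{-1}Z_2(1/\hbar+1/\sigma)$. This proves the first assertion.

A tree with three marked points has a unique vertex at which no branch carries more than one of them. Sorting the trees by this vertex gives
$$\sum_dq^d\langle\alpha,\beta,\gamma\rangle_d=\sum_p\frac{R_p(\alpha;0)R_p(\beta;0)R_p(\gamma;0)}{\Lambda_p\,(1-f_p'(u_p))}=\sum_p\kappa_p\,\chi_p(\alpha)\chi_p(\beta)\chi_p(\gamma),$$
where each $\kappa_p$ is a unit of $K[[q]]$. Putting $\beta=1$ shows that $(\alpha,\gamma)=\sum_p\kappa_p\chi_p(\alpha)\chi_p(\gamma)$. Modulo $q$, the map $(\chi_p)_{p\in V}$ is restriction to the fixed points, so it is a linear isomorphism. Comparing the two resulting expressions for $(\alpha*\beta,\gamma)$, for all $\gamma$, gives $\chi_p(\alpha*\beta)=\chi_p(\alpha)\chi_p(\beta)$.
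\end{proof}

Now fix an edge $e$ from $p$ to $p'$ with weight $w$. Let $\mathcal O=S_{(w)}\subset K$ be the discrete valuation ring of rational functions with no pole along $w=0$.

\begin{lemma}\label{pole}
Let $\gamma$ be the equivariant first Chern class of $M$. The coefficient of $q^{d_e}$ in $\chi_p(\gamma)$ does not lie in $\mathcal O$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the ring obtained from $S[\hbar]$ by inverting $\hbar$ and all $\hbar+\sigma$ with $\sigma\in\Sigma_p$. By Lemma~\ref{char}, each $q$-coefficient of $L_p(\alpha)$ becomes a polynomial in $\hbar$ over $K$ after multiplication by a product of these linear forms. By Theorem~\ref{gw}, its expansion at $\hbar=\infty$ has coefficients in $S$. So that polynomial lies in $S[\hbar]$, and the $q$-coefficient lies in $\mathcal A$.

Since $L_p(1)=1+O(q)$, the coefficients $\rho_d$ of
$$\sum_d\rho_dq^d=\frac{L_p(\gamma)}{L_p(1)}=\frac{R_p(\gamma;\hbar)}{R_p(1;\hbar)}$$
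also lie in $\mathcal A$. The last expression shows that they have no pole at $\hbar=0$, and that their values there are the coefficients of $\chi_p(\gamma)$.

The terms of \eqref{Rp} with $\sigma=w/m$ are divisible by $q^{md_e}$. So $\rho_{d_e}$ has at most a simple pole at $\hbar=-w$, and no pole at $\hbar=-w/m$ for $m\geq2$. The other elements of $\Sigma_p$ are not proportional to $w$. Hence
$$\rho_{d_e}=\frac h{\hbar+w},$$
where $h$ belongs to the local ring of $S[\hbar]$ at the prime ideal $(w,\hbar)$.

A branch of degree $d_e$ with initial weight $w$ consists of the edge $e$ alone. By Theorem~\ref{gw},
$$T_w(\alpha)=-\frac{U}{w^2}\,\alpha(p')\,q^{d_e}+O(q^{d_e+1}),\qquad U=\prod_iw_i\,B(w,w_i,a_i).$$
Each linear factor of $U$ has the form $w_i+jw$, so $U$ is a unit of $\mathcal O$. Taking the residue at $\hbar=-w$ and using Lemma~\ref{c1}, we find
$$h|_{\hbar=-w}=-\frac Uw\big(\gamma(p')-\gamma(p)\big)=\frac Uw\big(\Gamma_p-\Gamma_{p'}\big)=d_eU .$$
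Thus $h$ is nonzero modulo $(w,\hbar)$, and $h|_{\hbar=0}$ is a unit of $\mathcal O$. So $\rho_{d_e}|_{\hbar=0}$ has a pole along $w=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{domain}]
We show that $\chi_p$ and $\chi_{p'}$ have the same kernel in $Q$. Put $\pi=\prod_iw_i$ and $\pi'=\prod_iw_i'$. These are units of $\mathcal O$, and $w$ divides $\pi'-\pi$. The class $[e]$ dual to the sphere $e$ has values $\pi$ at $p$, $\pi'$ at $p'$, and $0$ elsewhere. So
$$\frac{[e]}{\pi}+\frac{\pi'-\pi}{w\pi\pi'}\,[p']\ \in\ H_T^*(M)\otimes_S\mathcal O$$
is the idempotent with value $1$ at $p$ and $p'$, and value $0$ elsewhere.

The ring $\mathcal B=Q\otimes_{S[q]}\mathcal O[[q]]$ is $q$-adically complete, so this idempotent lifts to an idempotent $\varepsilon\in\mathcal B$. Then $\chi_r(\varepsilon)$ is $1$ for $r=p,p'$, and $0$ for the other fixed points. The summand $\varepsilon*\mathcal B$ is free over the local ring $\mathcal O[[q]]$. By Lemma~\ref{char}, multiplication by $\alpha\in Q$ on it has characteristic polynomial
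\begin{equation}\label{quad}
\big(X-\chi_p(\alpha)\big)\big(X-\chi_{p'}(\alpha)\big)\in\mathcal O[[q]][X].
\end{equation}

Suppose the kernels differ. After exchanging $p$ and $p'$ if necessary, there is $\beta\in Q$ with $\chi_{p'}(\beta)=0$ and $\chi_p(\beta)\neq0$. Apply \eqref{quad} to $\beta$ and to $\beta*\gamma$. The traces show that $\chi_p(\beta)$ and $\chi_p(\beta)\chi_p(\gamma)$ lie in $\mathcal O[[q]]$. So $\chi_p(\gamma)$ lies in the field of fractions of $\mathcal O[[q]]$. It is also integral over $\mathcal O[[q]]$, by \eqref{quad}. This ring is regular, hence integrally closed. So $\chi_p(\gamma)\in\mathcal O[[q]]$, contrary to Lemma~\ref{pole}.

The GKM graph is connected, so all the $\chi_r$ have the same kernel. By Lemma~\ref{char} that kernel is zero. Thus $Q$ embeds in the domain $K[[q]]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chain}]
Let $p$ and $r$ be fixed points. By Proposition~\ref{domain}, $[p]*[r]\neq0$. This product is homogeneous of degree $2n$, so it involves only powers $q^d$ with $d\leq2n$. Hence $\langle[p],[r],\alpha\rangle_d\neq0$ for some class $\alpha$ and some $d\leq2n$. By Theorem~\ref{gw} there is a decorated tree of degree $d$ with a vertex over $p$ and a vertex over $r$. Its image in the GKM graph contains a path from $p$ to $r$ of total area at most $d$.

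Since $d_e\geq1$, the $n$-valent graph has diameter at most $2n$. So $|V|\leq N_{2n}$, where $N_j=1+n\sum_{i<j}(n-1)^i$. For $n\geq2$ we have $N_3=n^3-n^2+n+1\leq n^3$, and $N_j\leq n^j$ for all $j\geq3$ follows by induction. Finally, $|V|$ is both the Euler characteristic and the sum of the Betti numbers, because the height is perfect and all its indices are even.
\end{proof}

\section{Proof of Theorem~\ref{finite}}

The cancellation of poles below is the one used for integration on graphs in \cite{GZ}. The universal labelling is a version of the extension studied in \cite{Ku}.

\begin{proof}[Proof of Theorem~\ref{finite}]
By Theorem~\ref{chain}, $M$ has at most $N=n^{2n}$ fixed points. The numbers $d_e=c_e$ are positive integers, and their sum is at most $D=6n^2N$ by Lemma~\ref{c1}. So Assumption B holds. By Theorem~\ref{degrees}, we can choose a matching along each edge with degrees bounded in terms of $n$.

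Call the graph, together with these matchings and their degrees, a \emph{type} of $M$. Here a matching is recorded as a bijection $e_i\mapsto e_i'$ between the other edges at the two ends. For each $n$ only finitely many types occur.

Fix a type. Let $\mathcal U$ be the abelian group generated by symbols $x_e$, one for each oriented edge, modulo torsion and the relations
$$x_{\bar e}=-x_e,\qquad x_{e_i'}=x_{e_i}-a_ix_e ,$$
where $\bar e$ is $e$ reversed. The graph is connected, so the $n$ symbols at one vertex generate $\mathcal U$. Thus $\mathcal U\cong\Z^r$ with $r\leq n$. For every $M$ of this type, $x_e\mapsto w_e$ defines a homomorphism from $\mathcal U$ to the weight lattice of $T$. This proves the last assertion of the theorem. It also shows that the $x_e$ at each vertex are pairwise independent.

Let $P$ be a homogeneous symmetric polynomial of degree $n$ in $n$ variables. Consider the rational function
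$$I_P=\sum_{p}\frac{P(x_e: e\text{ starts at }p)}{\prod_{e\text{ starts at }p}x_e}$$
on $\mathrm{Hom}(\mathcal U,\R)$. Each term has at most simple poles, along hyperplanes $x_e=0$. Fix one such hyperplane. The vertices whose denominators vanish on it are paired off by the edges $e$ for which $x_e$ vanishes on it. For one pair, with $x=x_e$, the two terms add up to
$$\frac1x\left(\frac{P(x,x_{e_1},\dots,x_{e_{n-1}})}{\prod_ix_{e_i}}-\frac{P(-x,x_{e_1'},\dots,x_{e_{n-1}'})}{\prod_ix_{e_i'}}\right).$$
The bracket is regular and zero at a general point of $x=0$, since $x_{e_i'}\equiv x_{e_i}$ modulo $x$. So $I_P$ has no poles. It is homogeneous of degree zero, and is therefore constant.

Evaluate $I_P$ at the point $x_e=w_e(\xi)$, with $\xi$ generic. By Theorem~\ref{abbv}, the value is the Chern number of $M$ defined by $P$. So all Chern numbers of $M$, including $\int_M\omega^n=\int_Mc_1^n$, depend only on the type. Chern numbers determine the complex cobordism class, and the theorem follows.
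\end{proof}

\end{document}
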